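\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qc}{\mathbb{Q}_p^{\mathrm{cyc}}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\tR}{\tilde{R}}
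\newcommand{\tS}{\tilde{S}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spa}{Spa}

\title{Finiteness of cohomology of local systems\\ on nonproper rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Zariski open subspace of a proper rigid analytic space over a finite extension of $\Qp$, such as the analytification of an algebraic variety. Let $V$ be a $\Qp$-local system on $X$, not assumed to admit a lattice, even near infinity. We show that the pro-\'etale cohomology of $V$ is finite-dimensional provided that no generalized Hodge--Tate weight of $V$ lies in $\{1,\dots,\dim X\}$, and that none of these values can be allowed. After tensoring with the period sheaf $\BB_e$, both geometric and arithmetic finiteness hold without restriction. The main step is a local monodromy theorem on punctured discs.
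\end{abstract}

Let $p$ be a prime, let $K$ be a finite extension of $\Qp$, and let $C$ be a completed algebraic closure of $K$. Local systems and their cohomology are taken on the pro-\'etale site. The \emph{weights} of a $\Qp$-local system are the Sen weights (generalized Hodge--Tate weights) of its stalks at classical points, normalized so that $\Qp(1)$ has weight $1$. Recall the exact sequence of period sheaves
\[
0 \to \Qp \to \BB_e \to \BB_{\dR}/\BB_{\dR}^+ \to 0,
\]
and that $B_e = \BB_e(C)$ is a principal ideal domain. Our main result is as follows.

\begin{theorem} \label{T:main}
Let $X$ be a Zariski open subspace of a proper (possibly singular) rigid analytic space over $K$, and put $d = \dim X$. Let $V$ be any $\Qp$-local system on $X$.
\begin{enumerate}
\item[(a)] The groups $H^i(X_C, V \otimes \BB_e)$ are finite free $B_e$-modules, and vanish for $i > 2d$.
\item[(b)] The groups $H^i(X, V \otimes \BB_e)$ are finite-dimensional over $\Qp$. Consequently, the exponential map $H^{i-1}(X, V \otimes \BB_{\dR}/\BB_{\dR}^+) \to H^i(X,V)$ has finite-dimensional kernel and cokernel.
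\item[(c)] Suppose either that $X$ is proper, or that no weight of $V$ lies in $\{1,\dots,d\}$. Then the groups $H^i(X,V)$ are finite-dimensional over $\Qp$, and vanish for $i > 2d+2$.
\end{enumerate}
The finiteness assertions also hold for cohomology with compact supports.
\end{theorem}

Since $V$ has only finitely many weights, (c) applies to all but finitely many Tate twists of any $V$. The excluded set cannot be reduced (Example~\ref{exa:affine}), and when (c) does not apply, (b) identifies the obstruction to finiteness. Part (a) is false for local systems which are only defined over $C$ (Example~\ref{exa:Kummer character}).

For $X$ smooth and proper, (c) is a theorem of Kedlaya and Liu \cite[Theorem~0.1(b)]{KL}. Their companion statement over algebraically closed fields is incorrect; counterexamples of Hansen and Scholze are recalled in the introductions of \cite{ALBM, LNRZ}. The geometric cohomology groups are instead Banach--Colmez spaces, as shown by Ansch\"utz, Le Bras and Mann \cite{ALBM}. The strongest result known to us is that of Li, Nizio\l, Reinecke and Zavyalov \cite{LNRZ}, who prove this, together with (c) and duality, for all proper $X$. What is new in Theorem~\ref{T:main} is the removal of properness.

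For nonproper $X$, constant coefficients have been treated by comparison with de Rham cohomology (e.g., \cite{bosco, CN}). If $V$ admits a lattice $V^+$, then $V^+$ extends to the Kummer \'etale site of a normal crossings compactification, and the theory of Diao, Lan, Liu and Zhu \cite{DLLZ} is available; note however that $H^i(X,V^+)[1/p]$ is usually not $H^i(X,V)$. A general $V$ has no such extension. For instance, one can pull back the Gross--Hopkins local system on $\mathbb{P}^1$ along a function with an essential singularity.

The main point of this paper is that such singularities disappear after a modification at the point $\infty$ of the Fargues--Fontaine curve. To a local system on a family of punctured discs we attach a differential module, and we prove that it is regular with rational exponents on a punctured disc whose radius depends only on $p$ and the rank (Theorem~\ref{T:monodromy}). The lattices which exist at individual Gauss points give a uniform bound on radii of convergence (\S\ref{S:uniform}). The Galois action then forces the Robba condition (\S\ref{S:Robba}), and Frobenius forces the exponents to be rational (\S\ref{S:exponents}). It follows that a modified cohomology does not change when a neighborhood of the boundary is removed, and the method of Cartan--Serre applies (\S\ref{S:CS}).

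Several of the tools are borrowed. The modification at $\infty$ is modeled on Berger's construction \cite{berger}; for other differential equations attached to local systems, and for monodromy theorems near a point of $X$, see \cite{CLWYZ, DMY, du}. The theory of exponents is due to Christol--Mebkhout and Dwork. The passage from fibers to families follows Kedlaya's generization of unipotence \cite{kedlaya-ss1}. The functor $L\eta$ of \cite{BMS} was applied in this context, for constant coefficients, by Le Bras and Bosco (see \cite{bosco}). As in \cite{KL}, finiteness finally comes from Cartan--Serre, here in the trace class form of Clausen and Scholze \cite{CS}.

\section{Period sheaves and Sen weights}

A proper space over $K$ is proper over $\Qp$, and $X_C$ is open and closed in $X \times_{\Qp} C$. We therefore assume from now on that $K = \Qp$, and write $G$ for its absolute Galois group. For the basic properties of period sheaves, see \cite{KL1} and \cite[Chapter~II]{FS}.

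\begin{defn}
For $Z$ affinoid perfectoid with tilt $\Spa(R,R^+)$ and $r>0$, put $|\sum p^k[x_k]|_r = \max_k p^{-k}|x_k|^r$. For $I \subset (0,\infty)$ a compact interval with rational endpoints, let $\BB_I(Z)$ be the completion of $W(R^+)[1/p[\varpi]]$, for $\varpi$ a pseudouniformizer, with respect to these norms for $r \in I$. Put $B_I = \BB_I(C)$. The function $\log |x|_r$ is convex in $r$, and Frobenius is an isomorphism $\varphi: \BB_{pI} \to \BB_I$. Put $q = [\epsilon]$ and $t = \log q$, where $\epsilon = (1,\zeta_p,\dots)$. For $b \in \Qp^\times$,
\begin{equation} \label{eq:q}
|q^b - 1|_r = p^{-pr/((p-1)|b|)} \qquad (r \leq |b|),
\end{equation}
and $q^b-1$ is a unit of $\BB_I$ if $I \subset (0,|b|)$. The sheaf $\BB_I/t$ is a product of copies of $\hO$, one for each power of $p$ in $I$. If $I = [a,pa]$ and $I' = [a,a]$ with $1/p < a < 1$, then
\begin{equation} \label{eq:AS}
\Qp \simeq [\BB_I \xrightarrow{\varphi-1} \BB_{I'}], \qquad \BB_e \simeq [\BB_I[1/t] \xrightarrow{\varphi-1} \BB_{I'}].
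\end{equation}

A \emph{$(\varphi,\Gamma)$-module} $E$ on a rigid space is a compatible family of finite locally free $\BB_I$-modules $E_I$ with semilinear isomorphisms $\varphi: E_{pI} \to E_I$. On affinoid perfectoids, $E_I$ is acyclic and has finite projective sections. Let $\overline{E}$ be the $\hO$-module obtained by reducing $E$ at $r=1$.
\end{defn}

The following is a variant of a lemma of Achinger \cite{achinger}. Write $\DD$ for the closed unit disc.

\begin{lemma} \label{L:charts}
Let $Z$ be a smooth affinoid such that $\Omega_Z$ has a basis $df_1,\dots,df_d$. Then there is a finite \'etale map $\psi: Z \to \DD^d$. Given a Berkovich point $x$ in the interior of $Z$, we may ensure that $0 < |\psi_i(x)| < 1$ for all $i$.
\end{lemma}
\begin{proof}
Scale so that $|f_i| \leq 1$, and choose a finite map $g: Z \to \DD^d$. If $x$ is interior, the residue class of $g_i(x)$ is algebraic over $\mathbb{F}_p$; replacing $g_i$ by a monic integral polynomial in $g_i$, we may assume $|g_i(x)| < 1$. Put $\psi_i = g_i^{p^N} + pf_i$. Then $\psi$ is finite because its reduction is, and is \'etale for large $N$ because $p^{-1} d\psi_i \to df_i$. If $\psi_i(x) = 0$, add $p$ to $\psi_i$.
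\end{proof}

Call an affinoid \emph{toric} if it is finite \'etale over a torus $\{|T_1| = \cdots = |T_d| = 1\}$. Since $\DD$ is covered by $\{|T|=1\}$ and $\{|T-1|=1\}$, toric affinoids form a basis of any smooth space.

\begin{remark} \label{R:Sen}
We recall what we need from Sen theory; see \cite[\S 2]{LZ}, \cite{tsuji} and \cite[Appendix~A]{DLLZ}. Let $X$ be smooth of pure dimension $d$, and let $P$ be a finite locally free $\hO$-module on $X$. Over a toric affinoid, $P$ descends to a finite projective module on a finite layer of the toric-cyclotomic tower. The Lie algebra of the tower acts on this module by linear operators $\Theta, \theta_1,\dots,\theta_d$ with $[\Theta,\theta_i] = \theta_i$, and the eigenvalues of $\Theta$ at classical points are the weights of $P$.

Below, $\Sigma$ always denotes a finite $G$-stable subset of $\overline{\mathbb{Q}}_p$. Call $\Sigma$ \emph{sparse} if no two of its elements differ by $1$.
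\begin{enumerate}
\item[(a)] A morphism between two such modules with disjoint sets of weights is zero, since it vanishes at all classical points.
\item[(b)] If $P$ has weights in a sparse set, then all $\theta_i$ vanish. Hence $P|_{X_C} = \calE \otimes \hO$ for a $G$-equivariant vector bundle $\calE$ on $X_C$ with the same weights. By \cite[\S 6]{scholze}, for $Z \subseteq X$ affinoid we then have $H^i(Z_C,P) = \Gamma(Z_C, \calE \otimes \Omega^i(-i))$.
\item[(c)] If $\calE$ is a $G$-equivariant vector bundle on $X_C$ with weights in $\Sigma$ and $0 \notin \Sigma$, then $R\Gamma(G, R\Gamma(U_C,\calE)) = 0$ for all open $U \subseteq X$.
\item[(d)] The weights of a $\Qp$-local system are constant on each connected component of $X$ \cite{shimizu}.
\end{enumerate}
\end{remark}

\begin{lemma} \label{L:modify}
Let $V$ be a local system on a smooth space, with weights in $\Sigma$. There are $(\varphi,\Gamma)$-modules $(V \otimes \BB_I)_I = E^0 \supseteq E^1 \supseteq \cdots \supseteq E^k = E$ such that $\overline{E}$ has weights in a sparse subset of $\Sigma$, and each $E^j/E^{j+1}$ is, at each zero of $t$, a finite locally free $\hO$-module with weights in a sparse subset of $\Sigma \cap (\Sigma - 1)$.
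\end{lemma}
\begin{proof}
We induct on $\#\Sigma$, starting from any $(\varphi,\Gamma)$-module $E^0$ whose reduction has weights in $\Sigma$. If $\Sigma$ is not sparse, then $\Sigma' = \{w \in \Sigma: w+1 \in \Sigma,\ w-1 \notin \Sigma\}$ is nonempty and sparse. The sum of the generalized eigenspaces of $\Theta$ for $\Sigma \setminus \Sigma'$ is stable under the $\theta_i$. \'Etale locally, we thus get a sequence $0 \to P'' \to \overline{E^0} \to P' \to 0$ in which $P'$ has weights in $\Sigma'$ and $P''$ has weights in $\Sigma \setminus \Sigma'$. By Remark~\ref{R:Sen}(a) it is unique, so it descends. Let $E^1$ be the kernel of the projection of $E^0$ to $P'$ at each zero of $t$. Then $\overline{E^1}$ is an extension of $P''$ by $P'(1)$, so it has weights in $\Sigma \setminus \Sigma'$.
\end{proof}

\section{Decompletion}

We next record a form of the Tate--Sen method, and the two towers to which it will be applied.

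\begin{defn} \label{D:tower}
A \emph{Tate tower} is a Banach ring $\tR$ with a continuous isometric action of $\gamma^{\Zp}$, together with closed subrings $R_0 \subseteq R_1 \subseteq \cdots$ and $\gamma$-stable decompositions $\tR = R_m \oplus R'_m$ of Banach $R_m$-modules, satisfying the following conditions for some $c \geq 1$.
\begin{enumerate}
\item[(i)] On each $R_m$, we have $\gamma^{p^j} \to 1$ in operator norm.
\item[(ii)] For each $j$ and all large $m$, $\gamma^{p^j}-1$ is bijective on $R'_m$, and the composition $\tau: \tR \to R'_m$ of the projection with its inverse has norm at most $c$.
\end{enumerate}
Let $\tM$ be a finite projective $\tR$-module with a continuous semilinear action of $\gamma^{\Zp}$. A \emph{descent} of $\tM$ to $R_m$ is a finite projective $R_m$-submodule $M$, stable under some $\gamma^{p^j}$, with $M \otimes \tR = \tM$. Call $x \in \tM$ \emph{locally analytic} if $\limsup_i |(\gamma^{p^j}-1)^i x|^{1/i} \to 0$ as $j \to \infty$.
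\end{defn}

\begin{lemma} \label{L:TS}
With notation as in Definition~\ref{D:tower}, the following hold.
\begin{enumerate}
\item[(a)] Suppose that the conclusion of \textup{(ii)} holds for some $g = \gamma^{p^j}$, $m$ and $c$. If $U$ is a $k \times k$ matrix over $\tR$ with $|U-1| < c^{-2}$, then for some $Y \in \GL_k(\tR)$, the matrix $U' = Y^{-1}Ug(Y)$ has entries in $R_m$ and $|U'-1| \leq c|U-1|$.
\item[(b)] For large $m$, $\tM$ has a descent to $R_m$.
\item[(c)] For any descent $M$, the set of locally analytic vectors is $\bigcup_{m} M \otimes R_{m}$. Moreover, for large $j$ and then large $m$, $\gamma^{p^j}-1$ is bijective on $M \otimes R'_{m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The projection to $R'_m$ is $(g-1)\tau$, so both projections have norm at most $c$. Write $U = 1+u$. For $y$ a matrix over $R'_m$ with $|y| \leq c|u|$, let $u'$ be the projection of $u + ug(y)$ to $R_m$. The map $y \mapsto \tau(yu' - u - ug(y))$ preserves this ball and has Lipschitz constant at most $c^2|u| < 1$. Its fixed point satisfies $Ug(1+y) = (1+y)(1+u')$.

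(b) Write $\tM = e\tR^k$ with $e$ idempotent. For $g = \gamma^{p^j}$, let $A$ be the matrix obtained by letting $g$ act, in $\tM$, on the columns of $e$. Put $U = A + (1-e)(1-g(e))$. The operator $x \mapsto Ug(x)$ on $\tR^k$ commutes with $e$ and induces the given action on $\tM$, and $U \to 1$ as $j \to \infty$. Take $j$ and then $m$ large, and apply (a). The matrix $e' = Y^{-1}eY$ satisfies $U'g(e') = e'U'$, as does its projection to $R'_m$. Since $|U'-1| < c^{-1}$, that projection is zero. Hence $Ye'R_m^k$ is a descent.

(c) Choose $e$ to present $M$. Then $U$ has entries in the ring of $M$, and $\gamma^{p^j} \to 1$ in operator norm on each $M \otimes R_m$. If $|U-1| < c^{-1}$ and $m$ is large, then $Ug-1$ is bijective on $(R'_m)^k$ with inverse of norm at most $c$. Both claims follow.
\end{proof}

In particular, after enlarging $m$, any two descents agree, and a descent is stable under $\gamma$ and under any given continuous semilinear operator or connection which commutes with $\gamma$ and preserves the $R_m$.

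\begin{example} \label{exa:Kummer}
Let $\tS$ be affinoid perfectoid over the completed cyclotomic field $\Qc$. For $J$ an interval, let $A_J$ be the annulus $-\log_p|T| \in J$, and let $\tilde{A}_J$ be its Kummer tower. We also write $T$ for $[T^\flat]$. For $J$ compact with rational endpoints, $\tR_{I,J} = \BB_I(\tS \times \tilde{A}_J)$ is the completion of $\BB_I(\tS)[T^{\pm 1/p^\infty}]$ for the supremum of the multiplicative seminorms
\[
\Big|\sum c_aT^a\Big|_{z} = \max_a |c_a|_{s,r}\, p^{-arv}, \qquad z = (s,r,v),
\]
where $s$ is a Berkovich point of $\tS$, $r \in I$ and $v \in J$. Their logarithms are convex in $(r,rv)$. The Kummer tower has a generator $\gamma$ with $\gamma(T^a) = q^aT^a$. Let $R_m$ be the subring of series with exponents in $p^{-m}\ZZ$, and put $R_{I,J} = R_0$. By \eqref{eq:q}, we get a Tate tower with $c = p^2$. The same holds for each variable on a polyannulus.

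Let $F_{s,r}$ be the completed residue field of $|\cdot|_{s,r}$. Let $L_{z,m}$ and $\tilde{L}_z$ be the completed residue fields of $R_m$ and $\tR_{I,J}$ at $z$, so that $L_z = L_{z,0}$ is a completion of $F_{s,r}(T)$ for a Gauss norm. Then $\tilde{L}_z$ is the completed orthogonal sum of the $T^aL_{z,m}$ for $0 \leq a < p^{-m}$. On $L_{z,m}$, the operator $\gamma^{p^j}-1$ has norm $|q^{p^{j-m}}-1|_r$. If $r \leq p^{m-j}$, this is less than $|q^{p^ja}-1|_r$ for all $a \neq 0$, so $\tau$ exists and has norm at most $|q^{p^{j-m}}-1|_r^{-1}$. Thus $\tilde{L}_z$ is also a Tate tower.
\end{example}

\begin{example} \label{exa:cyclo}
Take $\tS = \Spa \Qc$ and $r \leq p^{-2}$ rational, and put $F = F_{s,r}$ and $\pi = q-1$. Let $F_m$ be the closure of $\Qp(q^{1/p^m})$ in $F$. It is discretely valued, and has the orthogonal basis $(q^{1/p^m}-1)^i$, $0 \leq i < p^m$, over $F_0$. Hence $F$ is the completed sum of the $q^aF_0$ for $a \in \ZZ[1/p] \cap [0,1)$, and the resulting supremum norm is within a factor $|\pi|$ of the given norm.

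Let $\sigma$ act on $\Qc$ with cyclotomic character $1+p^2$. On $F_0$, we have $|\sigma-1| \leq |\pi|^{p^2-1} < |\pi|^p$. If $a$ has denominator $p^{k+1}$, then $\sigma^{p^k}$ multiplies $q^a$ by $q^{pu}$ with $u \in \Zp^\times$. So on the sum of the $q^aF_0$ with this denominator, $\sigma^{p^k}-1$ has an inverse of norm at most $|\pi|^{-p}$ for the supremum norm. The same is then true of its divisors $\sigma^{p^j}-1$ for $j \leq k$. Thus $(F,\sigma)$ is a Tate tower, with (ii) valid for all $m \geq j$. So is the ring of functions on a closed annulus over $F$, with $\sigma$ acting on coefficients.
\end{example}

\begin{lemma} \label{L:almost invariant}
In Example~\ref{exa:cyclo}, suppose that $y_k \in F$ satisfy $|y_k| = p^x$ for a fixed $x$, and $\sigma(y_k) - y_k \to 0$. Then $x \in \ZZ_{(p)}$.
\end{lemma}
\begin{proof}
By (ii) with $j=m=0$, we may assume $y_k \in F_0$. On $F_0$, the derivation $\log\sigma = \log(1+p^2)\,tq\,d/d\pi$ is a bounded multiple of $\sigma-1$, so $dy_k/d\pi \to 0$.

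Let $e$ be the denominator of $\log_p|\pi|$, and let $F'$ be the closure of $\Qp(\pi^e)$, which has value group $p^{\ZZ}$. Then $F_0$ is the orthogonal sum of the $\pi^iF'$ for $0 \leq i < e$. On $\pi^iF'$, the operator $\pi\,d/d\pi - i$ has norm at most $|e|$. If $x \notin \ZZ_{(p)}$, the dominant component of $y_k$ has $i/e \notin \ZZ_{(p)}$, that is, $|i| > |e|$. Hence $|\pi\,dy_k/d\pi| \geq |e|p^x$, a contradiction.
\end{proof}

\section{Uniform descent on punctured discs} \label{S:uniform}

The level $m$ in Lemma~\ref{L:TS}(b) could a priori grow as the annulus approaches the puncture. We show that it does not, and hence that for small $r$ one can descend to level $0$.

\begin{hypothesis} \label{H:local}
Through \S\ref{S:exponents}, either let $S$ be a toric affinoid and $\tS$ its toric tower over $C$, or let $S = \Spa\Qp$ and $\tS = \Spa\Qc$. Let $V$ be a local system of rank $n$ on $S \times \DD^*$, where $\DD^* = A_{[0,\infty)}$. Let $E$ be a $(\varphi,\Gamma)$-module with $E_I[1/t] = V \otimes \BB_I[1/t]$ such that $\overline{E}$ has weights in a sparse set. Put $\tM_{I,J} = E_I(\tS \times \tilde{A}_J)$ and $\tM_z = \tM_{I,J} \otimes \tilde{L}_z$.

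The Shilov boundary of $\tS$ is finite, as it lies over the Gauss point of a perfectoid torus. Call $z = (s,r,v)$ a \emph{corner} if $s$ is in this boundary and $r,v$ are endpoints of $I,J$. The norm of $\tR_{I,J}$ is the maximum over the corners, so $\tM_{I,J}$ is a closed subspace of the product of the finitely many corresponding $\tM_z$.
\end{hypothesis}

\begin{lemma}
The operator $\nabla = t^{-1}\log\gamma$ preserves every descent $M$ of $\tM_{I,J}$. It is a connection for the derivation $T\,d/dT$ and commutes with the Galois action.
\end{lemma}
\begin{proof}
On $R_m$ we have $\log\gamma = tT\,d/dT$, so $\log\gamma$ is linear on $M/t$. Its linear extension to $\tM_{I,J}/t$ does not depend on $M$, and the Galois group of $\tS \times \tilde{A}_J$ over $S \times A_J$ conjugates it by the cyclotomic character. At each zero of $t$, it therefore defines a morphism $\overline{E} \to \overline{E}(-1)$, which is zero by Remark~\ref{R:Sen}(a). The other claims are clear.
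\end{proof}

We need a uniform version of almost purity for Gauss fields.

\begin{lemma} \label{L:purity}
Given $N \geq 1$ and $\delta < 1$, there exists $m$ with the following property. Let $k$ be a perfectoid field containing $\Qc$, let $\calH$ be the completion of $k(T)$ for a Gauss norm with $|T| \in |k^\times|$, and put $\calH_m = \calH(T^{1/p^m})$. Then for every \'etale $\calH$-algebra $A$ of rank $N$, the algebra $A \otimes \calH_m$ has a basis of power-bounded elements whose discriminant has norm greater than $\delta$.
\end{lemma}
\begin{proof}
Rescaling $T$ by the untilt of an element of $k^\flat$, we may assume $|T|=1$. Then
\begin{equation} \label{eq:Frob}
\text{for each } x \in \calH_m \text{ there is } y \in \calH_{m+1} \text{ with } |x-y^p| \leq |px|.
\end{equation}
Suppose that for each $j$, a pair $(k_j,A_j)$ is a counterexample for $m=j$, and hence for all $m \leq j$. Fix a nonprincipal ultrafilter. Form the ultraproducts $\calH_m^*$ and $A^*$, that is, bounded sequences modulo those tending to $0$ along the ultrafilter, using spectral norms.

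The $\calH_m^*$ are complete valued fields containing $\Qc$ and satisfying \eqref{eq:Frob}, so their completed union is perfectoid. Each $A_j$ has a $\frac12$-orthogonal basis with norms in $[1/p,1]$, and these give a basis of $A^*$ over $\calH_0^*$. The norm of $A^*$ is power-multiplicative, so $A^*$ is reduced, hence \'etale of rank $N$.

By almost purity for perfectoid fields and approximation, for some $m$ the algebra $A^* \otimes \calH_m^*$ has a basis of elements of spectral norm less than $1$ whose discriminant has norm greater than $\delta$. These conditions are strict inequalities on polynomials in the structure constants and the coordinates of the basis. They therefore hold in $A_j \otimes \calH_m$ for infinitely many $j$, a contradiction.
\end{proof}

\begin{lemma} \label{L:small}
There exists $m_0$, depending only on $p$ and $n$, such that for every $z = (s,r,v)$ with $r$ rational and $v$ an integer, $\tM_z$ has a basis on which $\gamma_0 = \gamma^{p^{m_0}}$ acts by a matrix $U$ with $|U-1| \leq p^{-1/2p}$.
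\end{lemma}
\begin{proof}
Applying a power of $\varphi$, we may assume $1/p \leq r \leq 1$. Let $k$ be the residue field of $s$, let $\calH$ be the Gauss field over $k$ with $|T| = p^{-v}$, and let $\tilde{\calH}$ be the completed union of the $\calH_m$. Then $\tilde{L}_z$ is the completed fraction field of $\BB_{[r,r]}(\tilde{\calH})$, and $\tM_z$ is the base extension of $(V \otimes \BB_{[r,r]})(\tilde{\calH})$. The Galois group of $\calH$ is compact, so it preserves a lattice $V^+$ in the stalk of $V$.

Take $m_0$ from Lemma~\ref{L:purity} with $N = \#\GL_n(\mathbb{F}_p)$ and $\delta = p^{-1/n}$, and apply that lemma to the torsor of bases $\phi = (\phi_1,\dots,\phi_n)$ of $V^+/p$. Let $\mathfrak{o}$ be the valuation ring of a completed algebraic closure of $\calH$. We obtain functions $b_1,\dots,b_N$ from bases to $\mathfrak{o}$, equivariant over $\calH_{m_0}$, such that $\beta = \det(b_j(\phi))$ satisfies $|\beta|^n > p^{-1/2}$. The elements $\sum_\phi \phi_i \otimes b_j(\phi)$ of $V^+ \otimes \mathfrak{o}/p$ are Galois invariant over $\calH_{m_0}$, and their span contains $\beta (V^+ \otimes \mathfrak{o}/p)$. By Cauchy--Binet, some $n$ of them have determinant of norm greater than $p^{-1/2}$.

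Multiply these by the untilt of an element of $k^\flat$ of norm slightly less than $1$. By almost purity, they then lift to elements $e_1,\dots,e_n$ of $V^+ \otimes W(\mathfrak{o}^\flat)$ which are invariant over $\tilde{\calH}$. Their matrix $Y$ has $\det Y \equiv [x] \pmod p$ with $|x| > p^{-1/2}$. Hence $Y$ is invertible over $\BB_{[r,r]}$ and $|Y^{-1}|_r \leq p^{r/2}$. Since $\gamma_0(e_i) \equiv e_i$ modulo $(p,[p^\flat])$, we have $|\gamma_0(e_i)-e_i|_r \leq p^{-r}$. So $|U-1| \leq p^{-r/2}$.
\end{proof}

\begin{prop} \label{P:uniform}
There is a rational $r_0 > 0$, depending only on $p$ and $n$, with the following property. For $I \subset (0,r_0]$ and $J \subset [0,\infty)$, let $M_{I,J}$ be the set of locally analytic $x \in \tM_{I,J}$ for which the sequence $\nabla^jx$ is bounded. Then $M_{I,J}$ is a descent to $R_{I,J}$ on which $\nabla$ is power-bounded, and $\gamma-1$ is bijective on $\tM_{I,J}/M_{I,J}$. The formation of $M_{I,J}$ commutes with shrinking $I$ and $J$, base change in $\tS$, and pullback by $\varphi$.
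\end{prop}
\begin{proof}
Suppose that $M$ is any descent to $R_{I,J}$ having a norm for which $|\nabla| \leq 1$. By Lemma~\ref{L:TS}(c), the locally analytic vectors are $\bigoplus_{0 \leq a < 1} T^aM$. For $a \neq 0$, $\nabla$ multiplies norms on $T^aM$ by $|a|>1$. Hence $M = M_{I,J}$. This gives the compatibilities, and reduces us to constructing $M$ when $J$ has integer endpoints.

Put $q_0 = q^{p^{m_0}}$, and choose $r_0 < p^{-m_0}$ with $|q_0-1|_{r_0}^2 > p^{-1/2p}$. At each corner $z$, apply Lemma~\ref{L:TS}(a) to the matrix of Lemma~\ref{L:small}, with $m=0$ and $c = |q_0-1|_r^{-1}$. We get a descent $M_z$ of $\tM_z$ to $L_z$, with a norm for which $|\gamma_0-1| \leq |q_0-1|_r$. Since $|\log q_0|_r = \max_j |(q_0-1)^j/j|_r$, we have $|\nabla| \leq 1$ on $M_z$.

Now choose a descent $M'$ of $\tM_{I,J}$ to some $R_m$. Enlarging $m$, we may assume that its fiber at each corner is $\bigoplus_a T^aM_z$, where $a$ runs over $p^{-m}\ZZ \cap [0,1)$. Put $e = \prod_{a \neq 0}(1-\nabla/a)$. On $M_z$ we have $|e-1|<1$, while on $T^bM_z$ for $b \neq 0$ we have
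\[
|e| \leq |b|^{-1}\prod_{a \neq 0,b} |a-b|/|a| = |b|^{-1} < 1.
\]
So at each corner, $e^{p^k}$ converges to the projector onto $M_z$. It therefore converges on $M'$; let $M$ be the image of the limit. Applying the limit to the elements $T^{-a}x$ shows that $M' = \bigoplus_a T^aM$, so $M$ is the desired descent.

Finally, on $T^aM$ for $a \notin \ZZ$, the operator $\gamma_0-1$ acts as $(q_0^a-1) + q_0^a(\gamma_0-1)$. The first term is a unit, and at each corner it dominates the second, uniformly in $a$. Thus $\gamma_0-1$, and with it $\gamma-1$, is bijective on $\tM_{I,J}/M$.
\end{proof}

\section{The Robba condition} \label{S:Robba}

\begin{remark} \label{R:pde}
We recall some facts about a differential module $(M,\nabla)$ of rank $n$, for the derivation $T\,d/dT$, on an annulus over a complete extension of $\Qp$. At a Gauss point, put
\[
f = \max\Big\{0,\ \limsup_j j^{-1}\log_p \max_i \big|\tbinom{\nabla}{j}e_i\big|\Big\}
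\]
for any generators $e_i$, so that $p^{-f}$ is the intrinsic generic radius of convergence. The spectral radius of $\nabla$ satisfies $\max\{1,|\nabla|_{\mathrm{sp}}\} = \max\{1,p^{f-1/(p-1)}\}$. For $\zeta \in \mu_{p^\infty}$, put $\zeta^* = \sum_j (\zeta-1)^j\binom{\nabla}{j}$ when this converges.
\begin{enumerate}
\item[(a)] As a function of $\log_p|T|$, $f$ is convex and piecewise affine, and its nonzero slopes have absolute value at least $1/n$ \cite[\S 11.3]{kedlaya-course}.
\item[(b)] If $f < p/(p-1)$, then pullback along $T \mapsto T^p$ divides $f$ by $p$. If $f < 1/(p-1)$, then the $\mu_p$-invariants of $M$ form a differential module in the variable $T^p$, the \emph{antecedent}, for which $f$ is multiplied by $p$ \cite[\S 10.4]{kedlaya-course}.
\item[(c)] (Dwork--Robba) Suppose $f=0$ at a point, and let $N_j$ be the matrix of $\binom{\nabla}{j}$ on a basis there. Then $|N_j| \leq j^{n-1}\max_{i<n}|N_i|$ for $j \geq 1$ \cite[\S IV.3]{DGS}.
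\item[(d)] (Christol--Mebkhout) Suppose $f=0$ on an open annulus; this is the \emph{Robba condition}. Call $A \in \Zp^n$ an \emph{exponent} if on some closed subannulus of positive width, for some $k$ and all $m \geq 1$, there are sections $x_{m,1},\dots,x_{m,n}$ with $\zeta^*x_{m,i} = \zeta^{A_i}x_{m,i}$ for $\zeta \in \mu_{p^m}$, such that $|x_{m,i}| \leq p^{km}$ and $|x_{m,1} \wedge \cdots \wedge x_{m,n}| \geq 1$ at all radii. Any two exponents $A,A'$ are \emph{weakly equivalent}: for each $m$, after permuting $A'$, the entries of $A-A'$ are congruent modulo $p^m$ to integers of size $O(m)$. If there is an exponent $A$ with rational entries, then $M$ has a basis on which $\nabla$ acts by a constant matrix with eigenvalues congruent to $A$ modulo $\ZZ$ \cite[\S\S 13.4--13.6]{kedlaya-course}.
\end{enumerate}
\end{remark}

\begin{defn}
For $s$ a Berkovich point of $\tS$ and $r \leq r_0$, the modules $M_{I,J}$ define a differential module $M_{s,r}$ on the punctured disc over $F_{s,r}$. Let $f_s(r,v)$ be its invariant $f$ at $|T| = p^{-rv}$. If we identify $F_{s,r}$ with $F_{s,r/p}$ via $\varphi$, then $M_{s,r/p}$ is the pullback of $M_{s,r}$ along $T \mapsto T^p$. Put $v_0 = pn/r_0$.
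\end{defn}

\begin{lemma} \label{L:linear}
There exists $b_s \geq 0$ such that $f_s(r,v) = b_sr$ for all $r \leq r_0$ and $v \geq v_0$.
\end{lemma}
\begin{proof}
Since $\nabla$ is power-bounded, $0 \leq f_s \leq 1/(p-1)$. By Remark~\ref{R:pde}(a), $f_s(r,\cdot)$ is therefore constant for $rv \geq n$. By Remark~\ref{R:pde}(b), $f_s(r/p,v) = f_s(r,v)/p$. So for all $r \leq r_0$, $f_s(r,\cdot)$ is constant for $v \geq v_0$. The function $f_s(r,v_0)$ is convex in $r$, being an upper limit of convex functions, and it tends to $0$ with $r$. Hence $f_s(r,v_0)/r$ is nondecreasing. As it is invariant under $r \mapsto r/p$, it is constant.
\end{proof}

To show that $b_s=0$, we prove that on a long annulus the connection is close to one with a constant matrix, whose characteristic polynomial is nearly Galois invariant.

\begin{lemma} \label{L:long}
Let $(F,\sigma)$ be as in Example~\ref{exa:cyclo}. Let $M$ be a differential module of rank $n$ on a punctured disc over $F$, with a continuous semilinear action of $\sigma^{\Zp}$ commuting with $T$ and $\nabla$. Suppose that $|\nabla|_{\mathrm{sp}} = p^x$ at all radii, where $0<x<1$. Then $n!\,x \in \ZZ_{(p)}$.
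\end{lemma}
\begin{proof}
Rescaling $T$ by a power of $p$, we may assume that the punctured disc contains $|T|=1$. Fix a large integer $\ell$. By Lemma~\ref{L:TS}, on the annulus $p^{-\ell-1} \leq |T| \leq 1$ the triple $(M,\nabla,\sigma)$ descends to some $F_m$. Let $\mathfrak{o}$ be the valuation ring of $F_m$ and let $\varpi$ be a uniformizer. Choose $k$ prime to $p$ with $p^{-\ell-1} \leq |\varpi|^k \leq p^{-\ell}$, and let $\Lambda$ be the noetherian ring of functions bounded by $1$ on $|\varpi|^k \leq |T| \leq 1$ over $F_m$. The commuting operators $p\nabla$ and $\sigma^{\pm 1}$ are power-bounded, so they preserve a finitely generated $\Lambda$-lattice in the descended module.

Put $\Lambda' = \mathfrak{o}[[u,w]]/(uw-\varpi)$, viewed as a $\Lambda$-algebra via $T = u^k$, with $\sigma$ fixing $u$. This is a regular local ring of dimension $2$, graded by $\ZZ/k$ with $u$ in degree $1$, and stable under $T\,d/dT = k^{-1}u\,d/du$. The reflexive hull of the base extension of our lattice to $\Lambda'$ is therefore free, graded, and stable under $p\nabla$ and $\sigma^{\pm1}$. By Nakayama's lemma, it has a homogeneous basis $e'_1,\dots,e'_n$. Represent the degrees by integers $d_i$ lying in an interval of length at most $k-k/n$. Then the $e_i = u^{-d_i}e'_i$ form a basis of $M$ on the open annulus. Let $N$ and $P$ be the matrices of $\nabla$ and $\sigma$ on this basis. Their entries are Laurent series in $T$, and
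\[
(u^{d_j-d_i}N_{ij}) \in p^{-1}\mathrm{M}_n(\Lambda'), \qquad (u^{d_j-d_i}P_{ij}) \in \GL_n(\Lambda').
\]

We now work at the middle radius $|u| = |\varpi|^{1/2}$, with the norm making the $e'_i$ orthonormal. There, a term $a u^l$ of an element of $\Lambda'$ has norm at most $|\varpi|^{|l|/2}$. For $l \neq 0$, the integer $kl+d_j-d_i$ has absolute value at least $k/n$. So if $N_0,P_0$ are the constant terms of $N,P$ and $\delta = p^{-\ell/2n}$, then
\[
|N_0| \leq p, \quad |N-N_0| \leq p\delta, \qquad |P_0^{\pm1}| \leq 1, \quad |P-P_0| \leq \delta.
\]
The relation $P\sigma(N) = NP + T\,dP/dT$ now gives $|\sigma(N_0) - P_0^{-1}N_0P_0| \leq p\delta$. Hence each coefficient $y$ of the characteristic polynomial of $N_0$ satisfies $|\sigma(y)-y| \leq p^n\delta$.

After extending scalars, triangularize $N_0$ in a constant orthonormal basis. Then rescale the basis by successive powers of $p$, so that the entries off the diagonal have norm at most $1$. If $p^n\delta \leq 1$, then $\nabla$ differs from the diagonal matrix of eigenvalues of $N_0$ by an operator of norm at most $1$. Since $p^x>1$, the largest norm of an eigenvalue is $p^x$. So some coefficient $y$ has norm $p^{jx}$ with $1 \leq j \leq n$. As $\ell \to \infty$, some $j$ occurs infinitely often, and Lemma~\ref{L:almost invariant} gives $jx \in \ZZ_{(p)}$.
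\end{proof}

\begin{prop} \label{P:Robba}
We have $b_s = 0$ for every $s$.
\end{prop}
\begin{proof}
Suppose first that $\tS = \Spa\Qc$ and $b_s>0$. For large $k$, there is an open interval of $r \leq \min\{r_0,p^{-2}\}$ on which $x = p^kb_sr - 1/(p-1)$ lies in $(0,1)$. Choose a rational $r$ in it with $n!\,x \notin \ZZ_{(p)}$. By Remark~\ref{R:pde}(b), we can take the antecedent $k$ times of $M_{s,r}$ on the region $v>v_0$. The result is stable under $\sigma$ and has $|\nabla|_{\mathrm{sp}} = p^x$ at all radii. This contradicts Lemma~\ref{L:long}.

Suppose next that $S$ is toric and $s$ lies over a classical point $s_0$. Push forward $V$ and $E$ along the finite \'etale map $s_0 \times \DD^* \to \DD^*$, and apply the first case. By the characterization in Proposition~\ref{P:uniform}, for small $r$ the module $M_{s,r}$ is a direct summand of a scalar extension of the resulting differential module. Hence $f_s(r,v)=0$ for small $r$ and large $v$, so $b_s=0$.

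Finally, let $s$ be arbitrary, and choose sections of $M_{I,J}$ forming a basis at $(s,r_0,v_0)$. They form a basis at $(s',r_0,v_0)$ for $s'$ near $s$, and the norm of each matrix $N_j$ in Remark~\ref{R:pde}(c) is continuous in $s'$. The inequalities stated there hold at the points $s'$ lying over classical points. These points are dense, so the inequalities hold at $s$. Hence $b_s=0$.
\end{proof}

\section{Exponents and local monodromy} \label{S:exponents}

\begin{theorem} \label{T:monodromy}
Under Hypothesis~\ref{H:local}, put $N = p^{n!}-1$. For every $s$, every rational $r \leq r_0$ and every $v_1>v_0$, the module $M_{s,r}$ has a basis on the annulus $v_0<v<v_1$ on which $\nabla$ acts by a constant matrix with eigenvalues in $\frac1N\ZZ$.
\end{theorem}
\begin{proof}
We carry out Dwork's construction of exponents for all radii in $I = [r/p,r]$ at once. Choose $J \subset (v_0,v_1)$ of positive length, and let $M$ be the base change of $M_{I,J}$ to $s$. View $I \times J$ as a trapezoid $\Delta$ via $(r',v) \mapsto (r',r'v)$. By Proposition~\ref{P:Robba} and Remark~\ref{R:pde}(c) at the vertices of $\Delta$, we have $|\binom{\nabla}{j}| = O(j^{n-1})$ on $M$. So the projectors
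\[
\Pi_{a,m} = p^{-m}\sum_{\zeta \in \mu_{p^m}}\zeta^{-a}\zeta^*
\]
are defined on $M$ and have norm $O(p^{mn})$.

Choose an interior point $z_0$ of $\Delta$ and elements $e_1,\dots,e_n \in M$ forming a basis at $z_0$. For $A \in \Zp^n$, put $\omega_{A,m} = \bigwedge_i \Pi_{A_i,m}e_i$. This is the sum of the $\omega_{A',m+1}$ over the lifts $A'$ of $A$ from $(\ZZ/p^m)^n$ to $(\ZZ/p^{m+1})^n$. We may thus choose $A$ so that $|\omega_{A,m}|_{z_0}$ is nondecreasing in $m \geq 0$. The convex function $\log|\omega_{A,m}|_z$ is at most $O(m)$ on $\Delta$ and is bounded below at $z_0$. It is therefore at least $-O(m)$ on all of $\Delta$. After scaling the $\Pi_{A_i,m}e_i$ by $p^{-km}$ for a suitable $k$, we see that $A$ is an exponent of both $M_{s,r}$ and $M_{s,r/p}$.

Since $M_{s,r/p}$ is the pullback of $M_{s,r}$ along $T \mapsto T^p$, it also has exponent $pA$. So $A$ and $pA$ are weakly equivalent. Iterating each permutation $n!$ times, we find that $NA_i$ is congruent modulo $p^m$ to an integer of size $O(m)$. These integers are eventually constant, so $NA_i \in \ZZ$. We conclude by Remark~\ref{R:pde}(d).
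\end{proof}

\begin{cor} \label{C:homotopy}
Fix $I \subset (0,r_0]$, and let $J \subset (v_0,\infty)$ be compact of positive length. Then $W = \ker(\nabla^n: M_{I,J} \to M_{I,J})$ is unchanged by shrinking $J$, and there are continuous Galois-equivariant projectors $\Pi: M_{I,J} \to W$ compatible with restriction. For $J'$ in the interior of $J$, there is a continuous equivariant map $h: M_{I,J} \to M_{I,J'}$ such that $h\nabla$ is the restriction of $1-\Pi$.
\end{cor}
\begin{proof}
Consider the finitely many pairs $(s,r)$ occurring in corners, and put $D = N\nabla$. By Theorem~\ref{T:monodromy}, the sections of $M_{s,r}$ over $J$ form a completed direct sum of finite-dimensional spaces $M^\lambda$ for $\lambda \in \ZZ$. On $M^\lambda$ we have $D = \lambda+\nu$, where $\nu^n=0$ and $\nu$ is bounded uniformly in $\lambda$. The norm on $M^\lambda$ of the restriction to $J'$ decays exponentially as $\lambda \to \pm\infty$.

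An element of $M_{I,J'}$ killed by $\nabla^n$ lies in $M^0$ for each pair $(s,r)$. Its coordinates, for a presentation of $M_{I,J}$ as a summand of a free module, are thus Laurent series which converge on $J$ for each pair. So it lies in $M_{I,J}$. This proves the first claim.

Now define polynomials
\[
P_l(X) = \prod_{j=1}^l(1-X^2/j^2)^n, \qquad Q_l = 1-(1-P_l)^n, \qquad H_l = (1-Q_l)/X.
\]
On $M^0$, we have $Q_l(D)=1$ and $H_l(D)=0$. On $M^\lambda$ for $0 \neq \lambda \in [-l,l]$, we have $Q_l(D)=0$ and $H_l(D)=D^{-1}$. We also have $P_l = \binom{l+X}{l}^n\binom{l-X}{l}^n$ and $|\binom{\pm\nu}{i}| = O(i^{n-1})$. So by Vandermonde's identity, on the remaining $M^\lambda$ both operators are bounded by a polynomial in the real absolute value of $\lambda$, uniformly in $l$. Hence $Q_l(D)$ and $NH_l(D)$ converge as maps from sections over $J$ to sections over $J'$. As this holds for each pair $(s,r)$, they converge as maps $M_{I,J} \to M_{I,J'}$. Take $\Pi$ and $h$ to be the limits.
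\end{proof}

\section{D\'ecalage and the method of Cartan--Serre} \label{S:CS}

\begin{hypothesis} \label{H:global}
Let $\overline{X}$ be smooth and proper of pure dimension $d \geq 1$, and let $X$ be the complement of a strict normal crossings divisor $\bigcup_i D_i$. Let $V$ be a local system of rank $n$ on $X$ with weights in $\Sigma$, and choose $E$ as in Lemma~\ref{L:modify}. We view cohomology complexes in the derived $\infty$-category of solid modules with semilinear $G$-action, as in \cite{bosco}.
\end{hypothesis}

\begin{defn} \label{D:K}
Let $I \subset (1/p,p)$. For $U \subseteq X$ open, put $\calG_I(U) = R\Gamma(U_C,E_I)$. For $Z \subseteq X$ affinoid, put $\calK_I(Z) = L\eta_t\calG_I(Z)$ \cite[\S 6]{BMS}. If $1 \notin I$, this is just $\calG_I(Z)$.

If $1 \in I$, represent $\calG_I(Z)$ by a \v{C}ech complex $C^\bullet$ of $t$-torsion-free modules. For $j \geq 0$, consider the subcomplex whose term in degree $i$ is
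\[
\{x \in t^{\min(i,j)}C^i: dx \in t^{\min(i+1,j)}C^{i+1}\}.
\]
These subcomplexes decrease from $C^\bullet$ to $\eta_tC^\bullet$, with successive quotients $\tau^{>j}(t^jC^\bullet/t^{j+1}C^\bullet)$. Let $\calE$ be the vector bundle attached to $\overline{E}$ by Remark~\ref{R:Sen}(b). Then the cone of $\calK_I(Z) \to \calG_I(Z)$ has a functorial finite filtration with graded pieces
\begin{equation} \label{eq:pieces}
\Gamma(Z_C,\calE \otimes \Omega^i(j-i))[-i] \qquad (0 \leq j < i \leq d).
\end{equation}
By Tate acyclicity, $\calK_I$ therefore satisfies descent on affinoids. We extend it to a sheaf of complexes on $X$.
\end{defn}

\begin{prop} \label{P:collar}
Let $S \times \DD^*$ be an open subspace of $X$, with $S$ smooth. For nonempty open intervals $J' \subseteq J \subseteq (v_0,\infty)$, the map $\calK_I(S \times A_J) \to \calK_I(S \times A_{J'})$ is an isomorphism.
\end{prop}
\begin{proof}
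Both sides are sheaves in $S$ concentrated in nonnegative degrees, so we may assume that $S$ is toric. Since $L\eta_t$ commutes with $\varphi$, we may move $I$ into $(0,r_0]$. Let $\Gamma \cong \Zp^d$ be the geometric Galois group of the tower. For compact $J_1 \subset (v_0,\infty)$, Proposition~\ref{P:uniform} and Corollary~\ref{C:homotopy} give
\[
\calG_I(S \times A_{J_1}) = R\Gamma(\Gamma,M_{I,J_1}) = R\Gamma(\Gamma,W) \oplus R\Gamma(\Gamma,\ker\Pi).
\]
On $\ker\Pi$, the restriction to an interval in the interior of $J_1$, multiplied by $t$, equals $h\log\gamma$. This is zero on cohomology, because $\log\gamma$ is the product of $\gamma-1$ with a continuous equivariant operator. The cohomology groups of $L\eta_t$ are the quotients $H^i/H^i[t]$ of the original ones \cite[Lemma~6.4]{BMS}. So after applying $L\eta_t$, the restriction is zero on the cohomology of the second summand. Taking derived limits over $J_1$, we see that both sides equal $L\eta_tR\Gamma(\Gamma,W)$.
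\end{proof}

\begin{defn} \label{D:box}
Choose a finite affinoid covering of $\overline{X}$ and local equations $T_i$ of the $D_i$ whose ratios on overlaps have absolute value $1$. Such equations come from a formal model on which the ideals of the $D_i$ extend to invertible ideals. The functions $v_i = -\log_p|T_i|$ are then globally defined. After refining the covering, we may assume that on each member, those $T_i$ which are not units are among the coordinates of an \'etale map to affine space.

Let $Z$ be a finite intersection of members, with the coordinates of one of them. For a large integer $c$, there is an isomorphism preserving all coordinates
\begin{equation} \label{eq:tube}
Z \cap \{v_i \geq c\} \cong (Z \cap D_i) \times \{|T_i| \leq p^{-c}\}.
\end{equation}
Indeed, both sides come from quasicompact spaces \'etale over affine space which agree over $T_i=0$ (compare \cite[Theorem~1.18]{kiehl}). Fix $c$ which works for all $Z$ and $i$, and which exceeds $v_j$ on each member where $T_j$ is a unit. Put $c_0 = c+v_0$.

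A \emph{box} is an open subspace of $X$ defined, on the Berkovich space, by conditions $v_i \in J_i$. Here each $J_i$ is either $(-\infty,b)$ with $c_0<b \leq \infty$, or $(a,b)$ with $c_0 \leq a<b \leq \infty$. The \emph{type} of the box is the set of indices of the first kind. Note that $X$ is a box.
\end{defn}

\begin{lemma} \label{L:boxes}
If $U' \subseteq U$ are boxes of the same type, then $\calK_I(U) \to \calK_I(U')$ is an isomorphism.
\end{lemma}
\begin{proof}
We may assume that only one interval $J_i$ changes. If it changes from $(-\infty,b)$ to $(-\infty,b')$, then by Mayer--Vietoris we may replace these intervals by $(c_0,b)$ and $(c_0,b')$. By \v{C}ech descent, it then suffices to check the claim after intersecting with each $Z$ in Definition~\ref{D:box}. Under \eqref{eq:tube}, the conditions on the other $v_j$ only involve the first factor. So Proposition~\ref{P:collar} applies.
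\end{proof}

\begin{prop} \label{P:perfect}
For every box $U$, $\calK_I(U)$ is a perfect complex of $B_I$-modules with cohomology in degrees $[0,2d]$.
\end{prop}
\begin{proof}
Put $P = \calK_I(U)$. Replacing the $J_i$ by smaller closed intervals, we obtain a compact $Z \subset U$ having a basis of Berkovich neighborhoods which are boxes of the same type as $U$. By Lemma~\ref{L:boxes}, $\calK_I$ takes the value $P$ on all of them. In particular, $P$ is a retract of $\calK_I(Z)$. On toric affinoids, $\calG_I$ and hence $\calK_I$ live in degrees $[0,d]$, and $Z$ has cohomological dimension at most $d$ \cite[Proposition~2.5.8]{dJvdP}. This gives the bound on degrees.

Dualizable complexes of solid $B_I$-modules are perfect \cite[\S 5]{andreychev}. So it suffices to show that $\Psi(P)=0$, where $\Psi$ is the exact functor
\[
\Psi(Q) = \Cone\big(P^\vee \otimes_{B_I}^L Q \to R\underline{\mathrm{Hom}}_{B_I}(P,Q)\big).
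\]
For $Z' \subseteq Z$ compact, take the colimit of $\Psi(\calK_I(U'))$ over the Berkovich neighborhoods $U'$ of $Z'$ in $X$. This functor of $Z'$ is continuous and satisfies Mayer--Vietoris, so it comes from a sheaf on the Berkovich space of $Z$ \cite[Theorem~7.3.4.9]{lurie}. The global sections of this sheaf are $\Psi(P)$. The space has finite covering dimension \cite[Theorem~3.2.6]{berkovich}, so by \cite[\S 7.2]{lurie} it suffices to show that the stalks vanish.

A point $x$ has arbitrarily small affinoid neighborhoods, and it is interior to them because $\overline{X}$ is proper. Apply Lemma~\ref{L:charts} to such a neighborhood. Choose closed polyannuli $A_1,A_2,\dots$ in $\DD^d$ containing $\psi(x)$, each in the interior of the previous one. It is enough to show that the colimit of the $\Psi(\calK_I(\psi^{-1}A_k))$ is zero.

Apply Lemma~\ref{L:TS} to $\psi_*E_I$ on the Kummer tower of $A_{1,C}$, one variable at a time. The estimates in its proof persist on smaller polyannuli. We find that $\calG_I(\psi^{-1}A_k)$ is a Koszul complex on $M \otimes R_m(A_k)$. Here $M$ is a fixed finite projective module, and $R_m(A_k)$ is the ring of convergent series over $B_I$ with exponents in $p^{-m}\ZZ^d$. Similarly, the pieces \eqref{eq:pieces} are base extensions of fixed finite projective modules to $R_0(A_k)/t$. So we need only check that the colimit of the $\Psi(R_m(A_k))$ vanishes for each $m$.

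Rescaled monomials form an orthonormal basis of $R_m(A_k)$ over $B_I$. On these bases, the transition maps are diagonal with entries tending to $0$, so they are of trace class. A trace class map $Q \to Q'$ induces a map $R\underline{\mathrm{Hom}}(P,Q) \to P^\vee \otimes^L Q'$ compatible with the transition maps on both sides \cite[Lecture~VIII]{CS}. The two colimits therefore agree, as desired.
\end{proof}

\section{Finiteness theorems and examples}

Let $\FF$ be the Fargues--Fontaine curve of $C$. The next statement says that the geometric cohomology of $V$ differs from that of a perfect complex on $\FF$ only by coherent cohomology.

\begin{theorem} \label{T:structure}
Under Hypothesis~\ref{H:global}, for each box $U$ (e.g., $U=X$) there is a $G$-equivariant perfect complex $\calK(U)$ on $\FF$, with cohomology in degrees $[0,2d]$ and unchanged by shrinking $U$ within its type, having the following properties.
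\begin{enumerate}
\item[(a)] We have $R\Gamma(U_C,V \otimes \BB_e) = \varinjlim_k R\Gamma(\FF,\calK(U)(k\infty))$.
\item[(b)] There is an equivariant map $R\Gamma(\FF,\calK(U)) \to R\Gamma(U_C,V)$. Its cone is a finite successive extension of complexes $R\Gamma(U_C,\calE')[-i]$, where $0 \leq i \leq d$ and $\calE'$ is an equivariant vector bundle with weights in $\{w-j: w \in \Sigma,\ 1 \leq j \leq d\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $I=[a,pa]$ as in \eqref{eq:AS}, and let $I'$ be either endpoint. On affinoid perfectoids over $C$, $\BB_{I'}$ is the cone of multiplication by $Y-p^i[p^\flat]^j$ on $\BB_I\langle Y\rangle$, for suitable integers $i,j$. Since $t$ is a unit in $B_{I'}$, it follows that $\calK_I(Z) \otimes^L_{B_I} B_{I'} = \calK_{I'}(Z)$ for quasicompact $Z$. A decreasing sequence of compact boxes is interleaved with open boxes. So by passing to the colimit and using Lemma~\ref{L:boxes}, we get the same identity for $U$. Hence $\varphi$ glues the perfect complex $\calK_I(U)$ to a perfect complex $\calK(U)$ on $\FF$, whose cohomology is the fiber of $\varphi-1: \calK_I(U) \to \calK_{[a,a]}(U)$.

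Now exhaust $U$ by compact boxes $Z$. Then $R\Gamma(U_C,V \otimes \BB_I[1/t])$ is the derived limit of the $\calK_I(Z)[1/t]$. By interleaving again, this is $\calK_I(U)[1/t]$. Together with \eqref{eq:AS}, this proves (a).

The map in (b) comes from $\calK_I(U) \to \calG_I(U) \to R\Gamma(U_C,V \otimes \BB_I)$ and \eqref{eq:AS}; over $[a,a]$ both arrows are isomorphisms. The cone of the first arrow is described by \eqref{eq:pieces}. By Lemma~\ref{L:modify} and Remark~\ref{R:Sen}(b), the cone of the second involves bundles with weights $w-i$, where $0 \leq i \leq d$ and $w,w+1 \in \Sigma$. For $i=0$, write $w = (w+1)-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We use two standard facts about $\FF$. First, $\FF \setminus \{\infty\}$ corresponds under GAGA to the spectrum of $B_e$, and $\infty$ is the only closed point with a finite $G$-orbit \cite[\S 10.1]{FF}. In particular, a finitely generated $B_e$-module with a semilinear $G$-action is free.

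Second, for an equivariant coherent sheaf $\mathcal{F}$, the complex $R\Gamma(G,R\Gamma(\FF,\mathcal{F}))$ has finite-dimensional cohomology in degrees $[0,2]$. For vector bundles, this is Liu's finiteness theorem for $(\varphi,\Gamma)$-modules over the Robba ring \cite{liu}. For torsion sheaves it follows from Sen theory, which also shows that the complex attached to $\mathcal{F}(k\infty)$ is independent of $k$ for large $k$.

Assume first Hypothesis~\ref{H:global}, with $\Sigma$ the set of conjugates of weights of $V$. This set is finite by Remark~\ref{R:Sen}(d). Parts (a) and (b) follow from Theorem~\ref{T:structure}(a) and the two facts. For (c), consider the cone in Theorem~\ref{T:structure}(b). If no weight lies in $\{1,\dots,d\}$, it has no $G$-cohomology by Remark~\ref{R:Sen}(c). If $X$ is proper, it is built from finite-dimensional $C$-representations in degrees at most $2d$. In both cases (c) follows.

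For each of the coefficient sheaves, cohomology with compact supports is the colimit of the fibers of $R\Gamma(X) \to R\Gamma(X \setminus Z)$ over compact $Z$. We may take $Z$ to be the locus where $v_i \leq b$ for all $i$, with $b>c_0$. Then $X \setminus Z$ is the union of the boxes $\{v_i>b\}$, whose intersections are again boxes. The preceding arguments apply to these boxes, and show that their cohomology is finite and independent of $b$. Mayer--Vietoris gives the claim.

For general $X$, we induct on $d$. For $d=0$, apply the two facts to $V \otimes \calO_{\FF}$. For $d>0$, we may assume that $X$ is reduced. Resolution of singularities \cite{temkin} gives a proper map $X' \to X$ which is an isomorphism outside a Zariski closed subspace $Y$, with preimage $Y'$. We may arrange that the components of $X'$ are points or satisfy Hypothesis~\ref{H:global}, and that $Y$ and $Y'$ have dimension less than $d$ and are Zariski open in proper spaces. The square formed by these four spaces is a pushout of v-sheaves, and our cohomology groups can be computed in the v-topology. So there are triangles
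\[
R\Gamma(X) \to R\Gamma(X') \oplus R\Gamma(Y) \to R\Gamma(Y')
\]
for each coefficient sheaf, over $\Qp$ or $C$, with or without supports. Pullback creates no new weights, so the induction goes through. It also shows that $V$ has finitely many weights.
\end{proof}

We end by showing that the restrictions in Theorem~\ref{T:main} are needed.

\begin{example} \label{exa:affine}
Let $X$ be the affine space of dimension $d$. By a theorem of Colmez--Nizio\l\ and Le Bras \cite{CN}, $H^i(X_C,\Qp(i)) = \Omega^{i-1}(X_C)/\ker d$ for $i \geq 1$. Fix $j \in \{1,\dots,d\}$. In the Hochschild--Serre spectral sequence for $\Qp(j)$, row $0$ is finite-dimensional, and the other rows except row $j$ vanish. The invariants in row $j$ contain $\Omega^{j-1}(X)/\ker d$. Hence $H^j(X,\Qp(j))$ is infinite-dimensional.
\end{example}

\begin{example} \label{exa:Kummer character}
Let $V$ be the local system of rank $1$ on $\mathbb{G}_{m,C}$ on which $\gamma$ acts by $1+p^2$. Let $\xi \in B_e$ be prime, and let $q_\xi$ be the value of $q$ at a point lying over $\xi$; it is not a root of unity. Expanding in powers of $T$ shows that $H^0(V \otimes \BB_e/\xi)$ is nonzero exactly when $(1+p^2)q_\xi^a=1$ for some $a \in \ZZ[1/p]$. For $a \neq 0$, the element $(1+p^2)q^a-1$ of $W(\calO_C^\flat)$ is primitive of degree $2$, so it has one or two zeros, and $t$ does not vanish at them. Distinct positive integers $a$ prime to $p$ give distinct primes $\xi$.

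Thus $H^0(V \otimes \BB_e/\xi) \neq 0$ for a countably infinite set of the uncountably many primes $\xi$. If the cohomology of $V \otimes \BB_e$ were finitely generated, the dimension of this group would be constant outside a finite set. So Theorem~\ref{T:main}(a) fails for this $V$, although $V$ has a lattice.
\end{example}

\begin{remark}
One may ask whether Theorem~\ref{T:main} also holds for overconvergent affinoids. We do not prove this: Lemma~\ref{L:linear} and Lemma~\ref{L:long} use long annuli, which are not available at the boundary of an affinoid.
\end{remark}

\end{document}
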